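\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\oG}{\overline{\Gamma}}
\newcommand{\st}{\Gamma_{\rm st}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{ex}[teo]{Example}

\begin{document}
\title{The slope of fibrations with positive relative irregularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study relatively minimal fibrations $f:X\to B$ of a complex surface in curves of genus $g\ge2$, with arbitrary singular fibres. We prove:

1) The inequality $(g-q_f)K_f^2\ge4(g-1)\chi_f$, conjectured by Barja and Stoppino, whenever the relative irregularity satisfies $q_f\le g/2$. It was known for $q_f\le g/9$, and it can fail for $q_f=(g+1)/2$.

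2) The same inequality with the unitary rank $u_f$ in place of $q_f$, whenever $u_f\le g/2$.

3) An asymptotically sharp lower bound for the slope when $q_f>g/2$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The basic numerical invariants of a relatively minimal fibration $f:X\to B$ of a smooth complex projective surface, with fibres of genus $g\ge2$, are
$$K_f^2=(K_X-f^*K_B)^2,\qquad \chi_f=\deg f_*\omega_{X/B},\qquad q_f=q(X)-g(B).$$
Unless $f$ is locally trivial one has $\chi_f>0$, and the quotient $\lambda_f=K_f^2/\chi_f$ is called the {\bf slope}.

\medskip
{\bf Theorem (\cite{xiao}; see also \cite{ch})} {\it One has $\lambda_f\ge4(g-1)/g$. If $q_f>0$, then $\lambda_f\ge4$.}
\medskip

The second assertion, due to Xiao, suggests that the slope grows with the relative irregularity. Barja and Stoppino proposed a precise form of this principle.

\medskip
{\bf Conjecture (\cite[Conjecture 1.1]{bs})} {\it If $q_f<g-1$, then $\lambda_f\ge4(g-1)/(g-q_f)$.}
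\medskip

They proved the bound with $q_f$ replaced by $\lfloor m/2\rfloor$, where $m$ is the minimum of $q_f$ and the Clifford index of the general fibre. Bounds involving the Clifford index and the rank $u_f$ of the flat unitary summand of $f_*\omega_{X/B}$ were given in \cite{rs}. The closest results to ours are those of Lu and Zuo.

\medskip
{\bf Theorem (\cite{lz1}, \cite{lz2})} {\it The conjecture holds for hyperelliptic fibrations, and for all fibrations with $q_f\le g/9$. If $q_f>0$, then $\lambda_f>4(g-1)/(g-q_f/2)$. There are counterexamples to the conjecture with $g$ odd and arbitrarily large, and $q_f=(g+1)/2$.}
\medskip

We prove the conjecture in the whole range below these counterexamples.

\medskip
{\bf Theorem \ref{main}} {\it Let $f$ be a relatively minimal fibration of genus $g\ge2$ which is not locally trivial. Then
$$\lambda_f\ge\frac{4(g-1)}{g-\min\{q_f,\lfloor g/2\rfloor\}}.$$
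If $u_f\le g/2$, then also $\lambda_f\ge4(g-1)/(g-u_f)$.}
\medskip

Equality occurs for every pair $(g,q_f)$ with $1\le q_f\le g/2$ (Example \ref{sharp}). For $q_f>g/2$ the theorem gives $\lambda_f\ge8(g-1)/(g+1)$. This is asymptotically sharp, since the counterexamples of Lu and Zuo have slope less than $8$. We leave open the following question.

\medskip
{\bf Problem:} What is the exact minimum of the slope when $q_f>g/2$?
\medskip

We now describe the proof, which has a global and a local part.

The global part uses the height of the Gross--Schoen cycle. Zhang \cite{zhang} expressed this height through the self-intersection of the dualizing sheaf, and the heights of its transforms under correspondences through triple intersections on $X\times_BX$. He also proposed its positivity as a source of slope inequalities. The graph inequality needed to recover the classical semistable bound in this way is due to Cinkir \cite{cinkir}; see also \cite{djs}. We split the height according to the flat part of the cohomology of the fibres. One linear combination of the pieces gives $(g-q)K_f^2-4(g-1)\chi_f$ up to local terms, and its coefficients are nonnegative exactly when $q\le g/2$. We work with differential forms, in the manner of \cite{hr}, \cite{kaw} and \cite{dj}, so the flat part need not be defined over $\mathbb Q$. This occupies Sections 2 and 3.

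The local part, in Sections 4--6, shows that every singular fibre contributes a nonnegative term. Semistable reduction changes the slope, so fibres which are not semistable need an argument of their own. We filter the canonical forms by the eigenvalues of the monodromy and apply Clifford's theorem at each level, as Xiao \cite{xiao} did with the Harder--Narasimhan filtration. The loss in Clifford's theorem is then compensated by the local terms of the height.

\section{Generalities on metrized graphs}

Let $C$ be a connected nodal curve of arithmetic genus $g\ge2$. Let $\Gamma$ be its dual graph, with oriented edges of given positive lengths and total length $\ell(\Gamma)$. We write $\widetilde C_v$ for the normalized components and set
$$K=\sum_v\big(2g(\widetilde C_v)-2+{\rm val}(v)\big)\delta_v,\qquad k_0=\frac K{2g-2}.$$
The Laplacian $\Delta u$ is the distributional second derivative along the edges, plus the sum of the outgoing slopes at each vertex. A measure $a$ of mass zero has a {\bf current} $I_a=w'$, where $-\Delta w=a$. Thus $\int\varphi\,da=\int\varphi'I_a\,dx$. We put $\langle a,b\rangle=\int I_a\overline{I_b}\,dx$ and $\|a\|^2=\langle a,a\rangle$.

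Consider the $g$-dimensional space
$$V=\bigoplus_vH^0(\widetilde C_v,\omega)\oplus H_1(\Gamma,\C),$$
the graded space of $H^0(\omega_C)$ for the residue filtration. We view cycles as functions which are constant on each oriented edge. To $\sigma,\sigma'\in V$ we attach the measure
$$\rho(\sigma,\sigma')=\sum_v\Big(\frac i2\int\sigma_v\wedge\overline{\sigma'_v}\Big)\delta_v+\sigma(x)\overline{\sigma'(x)}\,dx.$$
Its mass defines a Hermitian product on $V$. An orthonormal basis gives measures $\rho_{ab}$, and we set $\rho=\sum\rho_{aa}$.

The measure $\mu=\rho-K/2$ is the canonical measure of $\Gamma$. Let $r(x,y)$ be the effective resistance, and write $r(a,b)=\iint r\,da\,db$. We recall from \cite{cr}, \cite{br} that $\langle a,b\rangle=-\frac12r(a,\bar b)$, and that for a constant $\tau$
$$\Delta_yr(x,y)=2\delta_x-2\mu,\qquad r(\delta_x,\mu)=2\tau,\qquad\int(\partial_xr(x,y))^2dx=4\tau.$$

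Fix a subspace $V_0\subset\bigoplus_vH^0(\widetilde C_v,\omega)$ of dimension $q$, with $1\le q\le g/2$, and let $V_1=V_0^\perp$. Choose the basis adapted to this splitting, with index sets $J_0,J_1$, and put $\nu=\sum_{a\in J_0}\rho_{aa}$.

\begin{df}\label{energies}
For a real measure $e$ of mass one, set
$$E_{ij}=\sum_{a\in J_i,\,b\in J_j}\|\rho_{ab}-\delta_{ab}e\|^2,\qquad E=E_{00}+2E_{01}+E_{11},$$
$$E_\rho=\|\rho-ge\|^2,\qquad E_\nu=\|\nu-qe\|^2,\qquad E_{\rho\nu}=\langle\rho-ge,\nu-qe\rangle.$$
With $c=(g-2q)/(2q+1)\ge0$, set
$$\Theta(e)=E_{11}-\|\mu-e\|^2+2E_\nu+c(E_{00}+2E_\nu).$$
\end{df}

Let $x$ be an interior point of an edge. The currents at $x$ of the measures $\rho_{ab}-\delta_{ab}e$ define a Hermitian operator $I(x)$ on $V$. Let $\gamma_x$ be the real cycle which represents the functional $\sigma\mapsto\sigma(x)$. It vanishes exactly when $x$ lies on a bridge.

\begin{lem}\label{eigen}
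One has $I(x)\gamma_x=I_{\mu-e}(x)\gamma_x$, and
$$\iint r(x,y)\gamma_x(y)^2\,dx\,dy=\frac{\ell(\Gamma)}4-\tau.$$
\end{lem}
\begin{proof}
Put $j(y)=-\frac12\partial_xr(x,y)$. Then $I_a(x)=\int j\,da$ and $\int j\,d\mu=0$. The function $j$ is harmonic away from $x$, where it jumps from $-\frac12$ to $\frac12$. Derivatives are orthogonal to cycles, so $j'=\delta_x-\gamma_x$. Since $j^2$ is continuous, every cycle $\gamma$ satisfies
$$\int j\gamma_x\gamma\,dy=-\frac12\int(j^2)'\gamma\,dy=0.$$
This proves the first assertion. With $r=r(x,\cdot)$, integration by parts gives
$$\int r\gamma_x^2\,dy=\int\gamma_xjr'\,dy=\frac12\int j^2\,\Delta r=\frac14-\int j^2d\mu.$$
Integrating over $x$ proves the second.
\end{proof}

\begin{lem}\label{identities}
For $e=k_0$ and $\bar r=\frac12r(e,e)$ one has
$$E_{00}+E_{01}=q\bar r+2E_{\rho\nu},\qquad(4g+2)\bar r=4E-10E_\rho+\tfrac12\ell(\Gamma).$$
\end{lem}
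\begin{proof}
Here $\rho-ge=\mu-e$, so $E_\rho=\tau-\bar r$ and $2E_{\rho\nu}=r(\nu,e)-2q\bar r$. For $a\in J_0$ the measure $\sum_b\rho_{ab}\otimes\overline{\rho_{ab}}$ is supported on the diagonal, whence $E_{00}+E_{01}=r(\nu,e)-q\bar r$. The sum over all $a,b$ equals $\gamma_x(y)^2dx\,dy$ off the diagonal. By Lemma \ref{eigen},
$$E=-\tfrac18\ell(\Gamma)+\tfrac12\tau+r(\rho,e)-g\bar r=-\tfrac18\ell(\Gamma)+\tfrac52\tau+(g-2)\bar r.$$
Both formulae follow.
\end{proof}

\begin{lem}\label{change}
If $k=k_0+\Delta\psi/(2g-2)$, then
$$\Theta(k)=\Theta(k_0)+\int\psi\,d(\nu-qk_0)-\frac{q+1}2\int\psi\,d(k-k_0).$$
\end{lem}
\begin{proof}
Expanding the squares and using $\rho-gk_0=\mu-k_0$, we find
$$\Theta(k)-\Theta(k_0)=-2(g-1)\langle\nu-qk_0,k-k_0\rangle+(g-1)(q+1)\|k-k_0\|^2.$$
Now use $\langle a,\Delta\psi\rangle=-\int\psi\,da$.
\end{proof}

\section{Nodal fibrations: the basic inequality}

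We write $B^\circ\subset B$ for the set of regular values of $f$.

\begin{df}
A {\bf flat system} is a local subsystem $\U$ of $R^1f_*\C$ on $B^\circ$ whose stalks consist of classes of holomorphic forms, and whose monodromy around each point of $B\setminus B^\circ$ is trivial.
\end{df}

In this section all fibres are reduced and nodal. We do not require relative minimality. We allow $X$ to have local equation $xy=t^\ell$ at a node, and give the corresponding edge the length $\ell$. We fix a flat system of rank $q$, with $1\le q\le g/2$.

Near a singular fibre the sections of $\U$ have constant $L^2$ products. They therefore extend to sections of $f_*\omega_{X/B}$, whose values at $t=0$ have no residues and are linearly independent. These values span the space $V_0$ attached to the fibre.

Put $\omega=\omega_{X/B}$ and $dd^c=\frac i{2\pi}\partial\bar\partial$. Choose a smooth metric on $\omega$ for which $dx/x$ has norm one near the nodes. Let $(2g-2)\xi$ be its Chern form, and let $e$ be the restriction of $\xi$ to the fibres. The fibre integral $A=f_*(\xi^2)$ is smooth on $B$, and $\int_BA=\omega^2/(2g-2)^2$.

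We now work over $B^\circ$. Locally on the base, a flat section $a$ of $R^1f_*\C$ is represented by a unique closed $1$-form $\tilde a$ which is harmonic on the fibres and satisfies $f_*(\tilde a\wedge\xi)=0$. Extend $a\mapsto\tilde a$ linearly over smooth functions on the base.

If $\sigma$ is a holomorphic section of $f_*\omega$, then $\tilde\sigma$ has type $(1,0)$. Indeed its $(0,1)$-part has the form $w\,d\bar t$, and $d\tilde\sigma$ is divisible by $dt$. So $w$ is holomorphic, hence constant, on each fibre, and the normalization forces $w=0$.

Let $\theta_a$ be the extensions of a smooth orthonormal frame of $f_*\omega$ whose vectors with index in $J_0$ span the fibres of $\U$. On $X\times_BX$, with superscripts denoting the two pull-backs, set
$$P_j=-\frac i2\sum_{a\in J_j}\big(\theta_a^1\wedge\bar\theta_a^2+\theta_a^2\wedge\bar\theta_a^1\big),\qquad P=P_0+P_1.$$
These are globally defined real $(1,1)$-forms. They are closed, because they arise from the flat tensors dual to the cup product on $\U\oplus\overline\U$ and on its orthogonal complement.

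Let $G(x,y)$ be the symmetric fibrewise Green function, with $-dd^c_yG=\delta_x-e$ and $\int G(x,y)e(y)=0$. Let $[{\rm diag}]$ be the current of the diagonal. We also write $f_*$ for integration over the fibres of $X\times_BX$.

\begin{lem}\label{forms}
\begin{enumerate}
\item $P=[{\rm diag}]+dd^cG-\xi^1-\xi^2+A$, where $\xi^1,\xi^2$ here denote the two pull-backs of $\xi$.
\item All the forms $f_*(P_iP_jP_k)$ are semipositive.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The right side $P'$ is a smooth closed $(1,1)$-form. On $X_t\times X_t$ it vanishes along both rulings, so it is harmonic. It is cohomologous to $P$ there, hence equal to it. Thus, modulo $dt\wedge d\bar t$, we have $P'-P=\eta\wedge d\bar t+\bar\eta\wedge dt$. The $(1,0)$-form $\eta$ is closed on the fibres, so it is a sum of holomorphic forms pulled back from the two factors.

Both $P$ and $P'$ give zero when they are multiplied by the pull-back of $\xi$ from one factor and integrated over that factor. Hence $\eta=0$. Being closed, $P'-P$ now comes from the base, and the same integration shows that it vanishes.

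(2) The product of three forms $\theta_a$ vanishes on the surface $X$. The remaining terms of $f_*(P_iP_jP_k)$ are of the form $\frac i8\zeta\wedge\bar\zeta$, where $\zeta=f_*(\theta_a\wedge\theta_b\wedge\bar\theta_c)$ has type $(1,0)$.
\end{proof}

For $2$-forms of integral zero on a smooth fibre put $\langle a,b\rangle=\iint G(x,y)a(x)\bar b(y)$. With $\rho_{ab}=\frac i2\theta_a\wedge\bar\theta_b|_{X_t}$, the formulae of Definition \ref{energies} define functions $E_{ij},E,E_\rho,E_\nu,E_{\rho\nu}$ on $B^\circ$. Let
$$R(x)=\lim_{y\to x}\big(G(x,y)+\log{\rm dist}(x,y)^2\big),\qquad\bar r=\int_{X_t}R\,e,$$
where the distance comes from the chosen metric.

\begin{prop}\label{positive}
On $B^\circ$ one has $(4g+2-6q)(g-1)A-dd^cU\ge0$, where
$$U=(4g+2-6q)\bar r+4E_\rho+2E+12E_\nu-12E_{\rho\nu}-6E_{01}+6c(E_{00}+2E_\nu).$$
\end{prop}
\begin{proof}
Let $D_i$ be the restriction of $-P_i$ to the diagonal, and $D=D_0+D_1$. Put $u_i=f_*(D_i\xi)-|J_i|A$. The integral of $P_iP_j$ over one factor is $-\delta_{ij}D_i$, and $f_*(GP_iP_j)=-2E_{ij}$. So Lemma \ref{forms} gives
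\begin{equation}\label{triple}
f_*(P_iP_jP)=f_*(D_iD_j)+2\delta_{ij}u_i-2dd^cE_{ij}.
\end{equation}
Restricting Lemma \ref{forms}(1) to the diagonal gives $D=2g\xi-A-dd^cR$. In particular $-dd^cR=2(\rho-ge)$ on the fibres. It follows that
\begin{align*}
u_0+u_1&=(g-1)A-dd^c\bar r,\\
f_*(D^2)&=4g(g-1)A-dd^c(4g\bar r+4E_\rho),\\
f_*(D_0D)&=2gu_0+2q(g-1)A-dd^c(2q\bar r+4E_{\rho\nu}).
\end{align*}
Choose a real function $w$ such that $D_0-2q\xi+dd^cw$ vanishes on the fibres. The square of this form is seminegative. Call its fibre integral $-H$, so that $H\ge0$. Expanding the square, we get
$$f_*(D_0^2)=4qu_0-H-4dd^cE_\nu.$$
Substituting in (\ref{triple}), we obtain
\begin{align*}
f_*(P^3)&=(4g+2)(g-1)A-dd^c\big((4g+2)\bar r+4E_\rho+2E\big),\\
f_*(P_0^2P)&=(4q+2)u_0-H-dd^c(4E_\nu+2E_{00}),\\
f_*(P_0P_1P)&=2(g-2q)u_0+2q(g-1)A+H\\
&\qquad+dd^c(4E_\nu-2q\bar r-4E_{\rho\nu}-2E_{01}).
\end{align*}
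Since $P_0^3+P_1^3=P^3-3P_0P_1P$, the form in the statement equals
$$f_*(P_0^3)+f_*(P_1^3)+3H+3c\big(f_*(P_0^2P)+H\big).$$
Every summand is semipositive.
\end{proof}

We need the leading term of $U$ at a singular fibre. Asymptotics of this kind are known for the Zhang--Kawazumi invariant (\cite{djs}, \cite{wilms}). We give a direct argument for the quantities used here.

\begin{lem}\label{asymptotics}
Let $t=0$ be a singular fibre and $L=-\log|t|^2$. After division by $L$, the functions $E_{ij},E_\rho,E_\nu,E_{\rho\nu},\bar r$ converge, as $t\to0$, to the corresponding invariants of $\Gamma$ for $e=k_0$.
\end{lem}
\begin{proof}
The fibre $X_t$ is the union of necks $\{xy=t^\ell,\ |x|,|y|<1\}$ and of thick pieces, which vary in a compact smooth family. We may assume that $e$ vanishes on the necks. On a neck use $s=-\log|x|^2\in(0,\ell L)$ and $\vartheta=\arg x$, and put $d=\min(s,\ell L-s)$. Let $p:X_t\to\Gamma$ contract the thick pieces to the vertices and be given by $s/L$ on the necks.

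Let $a_t$ be real $2$-forms of integral zero which are bounded on the thick pieces and have density $O(L^{-1}+\exp(-d/4))$ on the necks. Suppose that $p_*a_t\to a$ weakly. We claim that $\|a_t\|^2/L\to\|a\|^2$.

The norm $\|a_t\|$ is the supremum of $\int wa_t$ over the functions with $-\int w\,dd^cw=1$. Functions pulled back from $\Gamma$ give the lower bound. For the upper bound, average $w$ over the circles of the necks and over the thick pieces. The averages match up to $O(1)$ at the ends of the necks, so a bounded affine correction gives a continuous function $\bar w$ on $\Gamma$, with $\|\bar w'\|_{L^2}\le\sqrt L+O(1)$.

The Poincar\'e inequality on the thick pieces and on the circles gives $\int(w-\bar w\circ p)a_t=O(1)$, since the density of $a_t$ is bounded in $L^1$ and in $L^2$. So $\|a_t\|\le\sqrt L\,\|p_*a_t\|+O(1)$. Finally $\|p_*a_t\|\to\|a\|$, because $r$ is continuous. This proves the claim.

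Choose a holomorphic frame of $f_*\omega$ which begins with flat sections of $\U$ and is adapted to the residue filtration at $t=0$. On a neck each member has the form $(c(t)+O(\exp(-d/2)))\,dx/x$, where $c(t)$ is holomorphic and $c(0)$ is the residue. Divide the members with residues by $\sqrt L$ and apply the Gram--Schmidt process. The resulting forms $\rho_{ab}$ satisfy the above bounds, and $p_*\rho_{ab}$ tends to the measure $\rho_{ab}$ of Section 2. Also $p_*e\to k_0$. The claim and polarization now give all the assertions except the one on $\bar r$.

For $x$ in a thick piece, let $b_x$ be a radial bump form of mass one and fixed radius, centred at $x$. Then $\delta_x-b_x$ has a potential supported in the same disc, which gives $R(x)=\|b_x-e\|^2+O(1)$ uniformly in $x$. By the claim, $\bar r/L$ tends to $\int\|\delta_v-k_0\|^2dk_0(v)=\frac12r(k_0,k_0)$.
\end{proof}

\begin{teo}\label{nodal}
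For a nodal fibration with a flat system of rank $q$, $1\le q\le g/2$,
$$\frac{g-q}{4g-4}\,\omega^2-\deg f_*\omega\ \ge\sum_{\rm singular\ fibres}\Theta(k_0).$$
\end{teo}
\begin{proof}
By Lemmas \ref{asymptotics} and \ref{identities}, $U/L$ tends to $\frac12\ell(\Gamma)+6\Theta(k_0)$ at each singular fibre. By Proposition \ref{positive}, $-U$ is subharmonic on a punctured disc up to a smooth function on the disc. Hence the current $-dd^cU$ on $B$ has this limit as its mass at the puncture. Integrating over $B$, we get
$$\frac{2g+1-3q}{2g-2}\,\omega^2\ge\sum\Big(\frac12\ell(\Gamma)+6\Theta(k_0)\Big).$$
Noether's formula $\sum\ell(\Gamma)=12\deg f_*\omega-\omega^2$ concludes the proof.
\end{proof}

\section{Invariants of a singular fibre}

From now on $f:X\to B$ is any relatively minimal fibration with a flat system of rank $q$, $1\le q\le g/2$. Blow up the singular fibres to get $Y\to B$, whose fibres have simple normal crossings. Let $N$ be a common multiple of all their multiplicities. Make a cyclic base change of degree $N$, totally ramified over the critical values, and let $Y'$ be the normalized pull-back of $Y$.

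Fix a singular fibre $F$. Let $F_Y=\sum m_vC_v$ be its total transform in $Y$, let $\oG$ be its dual graph, and put
$$g_v=g(C_v),\qquad h(v)=1-1/m_v.$$
We recall the standard local description of $Y'$. Its special fibre $C$ is reduced and nodal, with an action of the cyclic Galois group $\G$. The preimage $C^v$ of $C_v$ is a smooth Galois cover of degree $m_v$; let $n_v$ be its number of components. Over an edge $\epsilon=vw$ of $\oG$ lie $n_\epsilon=\gcd(m_v,m_w)$ nodes. They have local equation $xy=t^\ell$, where $\ell=1/{\rm lcm}(m_v,m_w)$ and $t$ is a parameter on $B$. The relative dualizing sheaf $\omega'$ of $Y'$ is the pull-back of $K_{Y/B}+(F_Y)_{\rm red}-F_Y$.

We give the edges of the dual graph $\Gamma$ of $C$ these lengths $\ell$. Invariant functions on $\Gamma$ will also be evaluated at vertices of $\oG$.

\begin{df}
For a function $u$ on $\Gamma$ put $K_u=K+\Delta u$ and $\E(u)=\frac14\int u\,d(K+K_u)$. We call $u$ {\bf nef} if it is continuous and piecewise affine with integer slopes, and $K_u\ge0$.
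\end{df}

Integration by parts gives
\begin{equation}\label{increment}
\E(u+\varphi)-\E(u)=\frac12\int\varphi\,dK_{u+\varphi}+\frac14\int\varphi'^2dx.
\end{equation}

The pull-back of $K_{X/B}$ differs from $\omega'$ by a vertical Cartier divisor. Its coefficients, divided by $N$, define an invariant function $\psi$, affine with integer slope on each edge. The measure $K_\psi$ gives the degrees of this pull-back on the components of $C$. Its mass over $v$ is $m_vK_X\cdot C_v$ if $C_v$ is a component of $F$, in which case $\psi(v)=h(v)$. Over the exceptional curves its mass is zero. By relative minimality $\psi$ is nef, and $k=K_\psi/(2g-2)$ is a probability measure.

\begin{lem}\label{dominate}
If $u$ is nef and $u\le h$ at the vertices, then $u\le\psi$.
\end{lem}
\begin{proof}
The function $u-\psi$ is nonpositive on the support of $K_\psi$, and subharmonic elsewhere. Apply the maximum principle.
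\end{proof}

A form on $Y'$ or on $C$, or a vector of $V$, has {\bf weight} $a\in(0,1]$ if it transforms under $\G$ like $t^a$. Invariant forms have weight $1$. The space $V_0$ consists of invariant vectors, so $\nu$ has mass at most $g_v$ over $v$.

A meromorphic section $\sigma\ne0$ of $\omega'$ defines a function $u_\sigma$ on $\Gamma$. At a vertex it is $-{\rm ord}(\sigma)/N$. On an edge it is minus the monomial valuation of $\sigma/(dx/x)$, normalized so that $t$ has valuation $1$. Laurent expansion at the nodes gives the following familiar facts (cf. \cite{bn}).
\begin{itemize}
\item The slopes are integers. The outgoing slope at a node $p$ is $-({\rm ord}_p\eta+1)$, where $\eta$ is the leading form of $\sigma$ on the component.
\item If the horizontal poles of $\sigma$ avoid the nodes, then $K_{u_\sigma}\ge0$ away from the components which they meet.
\item If $\sigma$ has weight $a$, then $u_\sigma(v)+a\in\frac1{m_v}\Z$. In particular, if $u_\sigma(v)<0$, then $u_\sigma(v)+a\le h(v)$.
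\end{itemize}
By the last fact, a vector of $V$ of weight $a<1$ is supported over the vertices with $am_v\in\Z$ and the edges between them. These vertices satisfy $h(v)\ge a$.

Let $\chi_F$ be the sum, with multiplicities, of the weights less than $1$ in $V$. The effect of base change on $K_f^2$ and $\chi_f$ was studied by Tan \cite{tan}. In our notation it leads to the following statement.

\begin{prop}\label{localization}
One has $\displaystyle\frac{g-q}{4g-4}K_f^2-\chi_f\ge\sum_F\Lambda(F)$, where
$$\Lambda(F)=\Theta(k)+\E(\psi)+\int\psi\,dk-\int\psi\,d\nu-\chi_F.$$
\end{prop}
\begin{proof}
By the definition of $\psi$,
$$\omega'^2=N\Big(K_f^2-\sum_F\int\psi\,d(K+K_\psi)\Big).$$
Take a local basis of the Hodge bundle of $Y'$ made of forms $\sigma_j$ transforming like $t^{a_j}$, with $0\le a_j<1$. An invariant form $\eta=\sum c_j(t)t^{-a_j}\sigma_j$ is a regular section of $K_{Y/B}$ if and only if $u_\eta\le h$ at the vertices, that is, $\max u_\eta<1$. Since $\max u_\eta=\max_j(a_j-{\rm ord}\,c_j)$, this means that all $c_j$ are holomorphic. So the Hodge bundle of $Y'$ has degree $N(\chi_f-\sum\chi_F)$.

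Apply Theorem \ref{nodal} to $Y'$ and divide by $N$, noting that $\Theta$ scales linearly with the lengths. The contribution of $F$ is
$$\Theta(k_0)+\frac{g-q}2\int\psi\,d(k+k_0)-\chi_F.$$
By Lemma \ref{change} this equals $\Lambda(F)$.
\end{proof}

\section{A Clifford inequality for a singular fibre}

Let $Z_\beta$ be the full subgraph of $\oG$ on the vertices with $h\ge\beta$. Let $h(v,w)$ be the largest $\beta$ such that $v$ and $w$ lie in one component of $Z_\beta$. Put $\beta_0=1-1/\gcd(m_v)$.

For $0<\alpha<1$ and a node $p$ on $C^v$, let $b_p(\alpha)$ be the least value of ${\rm ord}_p\eta+1$, where $\eta$ ranges over the meromorphic forms on $C^v$ which are regular at $p$ and have a weight in $[\alpha,1]$. This number refers to the branch of $p$ on $C^v$, and is constant on $\G$-orbits.

\begin{lem}\label{lift}
There is an invariant function $u_p$ with integer slopes such that:
\begin{enumerate}
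\item $u_p=0$ over $v$, its outgoing slope at $p$ is $-b_p(\alpha)$, and $K_{u_p}\ge0$ away from the vertices over $v$;
\item $u_p(w)+\beta\le\min\{\beta,h(v,w)\}$ for all vertices $w$ and all $\beta\le\min\{\alpha,h(v)\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $\eta$ of weight $a\in[\alpha,1]$ realizing $b_p(\alpha)$. After multiplication by a function on $C_v$, we may assume it regular at all nodes. Extended by zero, it is a section of $\omega_C(T)$, for an invariant horizontal divisor $T>0$ meeting $C$ only at smooth points lying on $C^v$. Since $H^1(\omega_C(T))=0$, it lifts to a section $\sigma$ of $\omega'(T)$ of weight $a$ near $C$. The function $u=u_\sigma$ satisfies (1). For $w\ne v$ we have $u(w)<0$, and so $u(w)+a\le h(w)$.

We now modify $\sigma$ so that, for every $y>0$, the full subgraph $\{u+a\ge y\}$ of $\oG$ has no component which misses $v$. Suppose $\Omega$ is such a component, with $y$ maximal. Then $u+a=y<a$ on the vertices of $\Omega$. By convexity, $u$ has negative outgoing slope on every edge leaving $\Omega$. So the restriction of $t^{y-a}\sigma$ to the curve over $\Omega$, extended by zero, is a section of $\omega_C$ of weight $y$.

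Lift it to a regular section $\sigma'$ of weight $y$, and replace $\sigma$ by $\sigma-t^{a-y}\sigma'$. This leaves the restriction to $C$ and the higher levels unchanged, and removes $\Omega$ from the level $y$. The values at the vertices lie in $\frac1N\Z$, so the process ends.

Now let $w\ne v$ and $y=u(w)+a$. If $y>0$, there is a path from $w$ to $v$ whose vertices other than $v$ satisfy $h\ge y\ge u(w)+\beta$. Also $u(w)+\beta\le\beta\le h(v)$. This gives (2). If $y\le0$, or if $w=v$, then (2) is clear.
\end{proof}

Let $Z$ be a component of $Z_\beta$, where $0<\beta\le\alpha<1$. Let $V_\alpha(Z)\subset V$ be the span of the vectors supported over $Z$ with weight in $[\alpha,1]$. For a connected subgraph $S$ and a vertex $v\in S$ put
$$D_v=K(C^v)-\sum_pb_p(\alpha).$$
Here $K(C^v)$ is the mass of $K$ over $v$, and $p$ runs over the nodes on $C^v$ which lie over edges not in $S$.

\begin{prop}\label{clifford}
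If $V_\alpha(Z)\ne0$, there is a connected full subgraph $S\subset Z$, called a {\bf core}, over which $V_\alpha(Z)$ is supported, and such that
$$D_v\ge0\quad(v\in S),\qquad\sum_{v\in S}D_v\ge2\dim V_\alpha(Z)-2.$$
\end{prop}
\begin{proof}
For a positive integer $n$ put $\tilde n=\lfloor n(1-\alpha)\rfloor+1\le n$. The permutation representation on an orbit of size $n$ has exactly $\tilde n$ weights in $[\alpha,1]$. A representation induced from a $d$-dimensional representation of the stabilizer has at most $d\tilde n$ such weights.

Let $n_Z$ be the number of components of the preimage of $Z$ in $\Gamma$. We claim $\tilde n_Z=1$. This is clear if $Z=\oG$. Otherwise an edge $\epsilon$ joins $Z$ to a vertex $w$ with $h(w)<\alpha$, and $n_Z\le n_\epsilon\le m_w<1/(1-\alpha)$.

Let $l_v$ be the dimension of the part of $H^0(C^v,\omega)$ with weights in $[\alpha,1]$. The chain complex of the preimage of $Z$ gives, for $S=Z$,
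\begin{equation}\label{euler}
\dim V_\alpha(Z)-1=\sum_{v\in S}(l_v-\tilde n_v)+\sum_{\epsilon\in S}\tilde n_\epsilon.
\end{equation}
Let $T_v\subset C^v$ be the set of nodes over edges of $S$, and let $L_v$ be the part of $H^0(C^v,\omega(T_v))$ with weights in $[\alpha,1]$. If $T_v\ne\emptyset$, the residue sequence gives
$$\dim L_v=l_v+\sum_{v\in\epsilon\in S}\tilde n_\epsilon-\tilde n_v.$$

Suppose $L_v=0$. By (\ref{euler}), $v$ is not the only vertex of $S$. It has at most one edge in $S$, since otherwise a differential of the third kind on $C_v$ would pull back to an element of $L_v$. Remove $v$ and its edge. This preserves (\ref{euler}), and $V_\alpha(Z)$ is still supported over $S$. Repeating, we reach a graph $S$ with all $L_v\ne0$.

Put $B_v=\sum_p(b_p(\alpha)-1)p$, with $p$ as in the definition of $D_v$. Then $L_v\subset H^0(\omega(T_v-B_v))$, and $\omega(T_v-B_v)$ has degree $D_v$. In particular $D_v\ge0$. We claim that
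\begin{equation}\label{vertex}
2l_v-2\tilde n_v+\sum_{v\in\epsilon\in S}\tilde n_\epsilon\le D_v.
\end{equation}
If $l_v>0$, Clifford's theorem for $\omega(-B_v)$ on a component of $C^v$ gives
$$l_v\le\tilde n_v\Big(\frac{D_v-|T_v|}{2n_v}+1\Big),\qquad D_v\ge|T_v|.$$
Since $\sum\tilde n_\epsilon\le|T_v|$, we get (\ref{vertex}). If $l_v=0$, then (\ref{vertex}) follows from $\dim L_v\le\tilde n_v(D_v/n_v+1)$. Summing (\ref{vertex}) over $v$ and using (\ref{euler}) finishes the proof.
\end{proof}

Let $\st\subset\Gamma$ be obtained by repeatedly removing leaves of genus zero. The function
$$\Psi_0=\beta_0-{\rm dist}(\cdot,\st)$$
is nef, and $K_{\Psi_0}$ is supported on $\st$. It is the largest nef function which is at most $\beta_0$. Indeed $K$ has mass $-1$ on a rational tree attached by one edge, so a nef function decreases with slope at least $1$ on entering such a tree.

\begin{df}
An {\bf obstacle} is a function $O\ge\beta_0$ on the vertices of $\oG$ such that each set $\{O\ge\beta\}$ is a union of components of $Z_\beta$. Its {\bf envelope} is the largest nef function which is at most $O$ at the vertices.
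\end{df}

The envelope exists, because nef functions have uniformly bounded slopes and are stable under maxima and uniform limits. It is invariant by uniqueness. Note that an obstacle satisfies $O\le h$ and $O(w)\ge\min\{O(v),h(v,w)\}$.

\begin{lem}\label{envelope}
Let $\Psi$ be the envelope of an obstacle $O\le\alpha$, and let $S$ be a core as in Proposition \ref{clifford}.
\begin{enumerate}
\item The mass of $K_\Psi$ over $S$ is at least $2\dim V_\alpha(Z)-2$.
\item If $O\ge y$ on $S$, then $\Psi\ge y$ over $S$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $p$ be a node on $C^v$. By Lemma \ref{lift}, the function $\max\{\Psi,u_p+\Psi(v)\}$ is at most $O$ at the vertices. It is nef, since over $v$ its outgoing slopes are at least those of $\Psi$. So it equals $\Psi$, and the outgoing slope of $\Psi$ at $p$ is at least $-b_p(\alpha)$. The mass of $K_\Psi$ over $S$ is therefore at least $\sum D_v$.

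(2) Consider the function equal to $y$ over $S$ and to $y+\max_pu_p$ elsewhere, where $p$ runs over the nodes leaving $S$. It is nef because all $D_v\ge0$. It is at most $O$ at the vertices by Lemma \ref{lift}.
\end{proof}

\begin{lem}\label{exist}
If $g_v>0$ and $\alpha=h(v)>\beta_0$, there is a nonzero vector of weight $\alpha$ supported over the component of $Z_\alpha$ which contains $v$.
\end{lem}
\begin{proof}
Let $D'$ be the reduced sum of the $C_w$ with $\alpha m_w\in\Z$, that is, with $m_v\mid m_w$. Comparing orders along components, the sections of $\omega'$ of weight $\alpha$ are $t^\alpha$ times the sections of $K_{Y/B}+\lceil\alpha F_Y\rceil+D'-F_Y$. They vanish on $C$ exactly when the latter vanish on $D'$. So the part of $H^0(\omega_C)$ of weight $\alpha$ is $H^0(\omega_{D'}(\lceil\alpha F_Y\rceil))$.

Let $D$ be the connected component of $D'$ containing $C_v$. Since $\alpha>\beta_0$, it is not the whole fibre, and so $(\lceil\alpha F_Y\rceil-\alpha F_Y)\cdot D>0$. Hence
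$$\chi\big(\omega_D(\lceil\alpha F_Y\rceil)\big)=p_a(D)-1+\lceil\alpha F_Y\rceil\cdot D>0.$$
\end{proof}

\section{Positivity of the local invariant}

Consider the pairs $(\alpha,Z)$ such that $\beta_0<\alpha<1$, $Z$ is a component of $Z_\alpha$, and some nonzero vector of weight $\alpha$ is supported over $Z$. List them as $(\alpha_s,Z^s)$, $s=1,\dots,n$, with $\alpha_s$ nondecreasing.

For each $s$ choose such a unit vector $\sigma_s$. A bridge fixed by $\G$ splits $V$ equivariantly, so we may take $\sigma_s$ supported on one side of each such bridge. Two of the $\sigma_s$ have different weights or disjoint supports. They are therefore orthonormal. They lie in $V_1$, because $V_0$ has weight $1$.

Define obstacles by
$$O_0=\beta_0,\qquad O_s(w)=\max\big\{O_{s-1}(w),\ \min\{\alpha_s,h(v,w)\}\big\}\quad(v\in Z^s).$$
Let $\Psi_s$ be the envelope of $O_s$, and put
$$\varphi_0=\Psi_0,\qquad\varphi_s=\Psi_s-\Psi_{s-1},\qquad\varphi_\infty=\psi-\Psi_n.$$
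All these functions have integer slopes. We have $\varphi_s\ge0$ for $s\ge1$, and $\varphi_\infty\ge0$ by Lemma \ref{dominate}.

From now on we take $e=k$. Let $I_{11}(x)$ be the compression of $I(x)$ to $V_1$, and put
$$z=I_{\nu-qk},\qquad\widetilde I=I_{11}-\frac12\sum_{s=1}^n\varphi_s'\,\sigma_s\sigma_s^*.$$
We write $|\cdot|$ for the Hilbert--Schmidt norm.

\begin{prop}\label{squares}
One has $\Lambda(F)\ge\int_\Gamma Q\,dx$, where
$$Q=|\widetilde I|^2+2z^2-I_{\mu-k}^2+\frac14\varphi_0'^2-\frac1q\varphi_0'z+\frac14\varphi_\infty'^2.$$
\end{prop}
\begin{proof}
The obstacle $O_{s-1}$ has a constant value $\beta_s<\alpha_s$ on $Z^s$. For $\beta\in(\beta_s,\alpha_s]$ let $Z^s(\beta)$ be the component of $Z_\beta$ containing $Z^s$. On it we have $O_{s-1}=\beta_s$ and $O_s\ge\beta$. Put $R_s(\beta)=\dim V_{\alpha_s}(Z^s(\beta))$, and let $S_s(\beta)$ be a corresponding core.

\smallskip
{\em Step 1.} We show that
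\begin{equation}\label{count}
\chi_F+\int\psi\,d\nu\le g\beta_0+\sum_s\int_{\beta_s}^{\alpha_s}R_s(\beta)\,d\beta.
\end{equation}
The left side is at most $\int_0^1\big(d(\beta)+\sum_{v\in Z_\beta}g_v\big)d\beta$, where $d(\beta)$ is the number of weights of $V$ in $[\beta,1)$. This integrand is at most $g$.

For $\beta>\beta_0$ we split it over the components $Z$ of $Z_\beta$. If $Z$ contributes, it contains some $Z^s$ with $\alpha_s\ge\beta$; for the terms $g_v$ this is Lemma \ref{exist}. Take the first such $s$. Then $\beta_s<\beta$, and no vector supported over $Z$ has weight in $[\beta,\alpha_s)$. So $Z$ contributes at most $R_s(\beta)$, which proves (\ref{count}).

\smallskip
{\em Step 2.} By Lemma \ref{envelope}(2), $\Psi_{s-1}=\beta_s$ and $\Psi_s\ge\beta$ over $S_s(\beta)$. Thus $\varphi_s\ge\beta-\beta_s$ there, and Lemma \ref{envelope}(1) gives
$$\frac12\int\varphi_s\,dK_{\Psi_s}\ge\int_{\beta_s}^{\alpha_s}\big(R_s(\beta)-1\big)d\beta.$$
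Moreover $\varphi_s=\alpha_s-\beta_s$ over $S_s(\alpha_s)$, and so on the support of $\sigma_s$. The current of $\rho(\sigma_s,\sigma_s)-k$ is $I_s=\langle I\sigma_s,\sigma_s\rangle$. Hence
$$\int\varphi_s\,dk=\alpha_s-\beta_s-\int\varphi_s'I_s\,dx.$$
Together with (\ref{increment}), these formulae give
$$\E(\Psi_s)-\E(\Psi_{s-1})+\int\varphi_s\,dk\ge\int_{\beta_s}^{\alpha_s}R_s\,d\beta+\int\Big(\frac14\varphi_s'^2-\varphi_s'I_s\Big)dx.$$

\smallskip
{\em Step 3.} Since $\Psi_0=\beta_0$ on the supports of $K_{\Psi_0}$ and $\nu$, and since $\varphi_\infty\ge0$, we have in the same way
\begin{align*}
\E(\Psi_0)+\int\varphi_0\,dk&=g\beta_0+\int\Big(\frac14\varphi_0'^2-\frac1q\varphi_0'z\Big)dx,\\
\E(\psi)-\E(\Psi_n)+\int\varphi_\infty\,dk&\ge\frac14\int\varphi_\infty'^2dx.
\end{align*}
Add these to the inequalities of Step 2, and subtract (\ref{count}). The proposition follows, because
$$\Theta(k)\ge\int\big(|I_{11}|^2-I_{\mu-k}^2+2z^2\big)dx$$
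and $|\widetilde I|^2=|I_{11}|^2+\sum_s(\frac14\varphi_s'^2-\varphi_s'I_s)$.
\end{proof}

\begin{teo}\label{local}
For every singular fibre, $\Lambda(F)\ge0$.
\end{teo}
\begin{proof}
We show that $Q(x)\ge0$ at every interior point $x$ of an edge where the derivatives exist. Write $p_s=\varphi_s'(x)\in\Z$.

\smallskip
{\em Case 1: $x$ is not on a bridge.} Then $p_0=0$, and $\gamma_x$ is a nonzero vector of $V_1$. If $p_s\ne0$, then $x$ is outside the support of $\sigma_s$, so $\sigma_s\perp\gamma_x$. By Lemma \ref{eigen}, $I_{\mu-k}(x)$ is an eigenvalue of $\widetilde I$. Hence $Q\ge0$.

\smallskip
Now let $x$ lie on a bridge, oriented towards one of its sides $\Gamma_1$. Let $\Pi$ be the orthogonal projector of $V$ onto the vectors supported on $\Gamma_1$. Put $i={\rm rank}\,\Pi$, $\kappa=k(\Gamma_1)$ and $a=(2g-2)\kappa$. The current of a measure at $x$ is its mass on $\Gamma_1$, and $K(\Gamma_1)=2i-1$. Therefore
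$$I(x)=\Pi-\kappa,\qquad y:=I_{\mu-k}(x)=\tfrac12-\kappa,\qquad\psi'(x)=2i-1-a.$$

{\em Case 2: $x\notin\st$.} Take for $\Gamma_1$ the rational tree. Then $p_0=-1$ and $z=-q\kappa$, so
$$Q\ge2q^2\kappa^2-(\tfrac12-\kappa)^2+\tfrac14-\kappa=(2q^2-1)\kappa^2\ge0.$$

In the remaining cases $i\ge1$, and we shall choose $\Gamma_1$ with $\kappa\le\frac12$. Suppose that $Q<0$. Then $p_\infty=0$ and $|\widetilde I|^2+2z^2<y^2$. So $\sum_{s=1}^np_s=2i-1-a$, and all eigenvalues of the operator
$$M=\widetilde I+\kappa=\Pi_{11}-\frac12\sum p_s\sigma_s\sigma_s^*$$
on $V_1$ lie in $(-\frac12,\frac12)$.

\smallskip
{\em Case 3: the bridge is fixed by $\G$.} Each $\sigma_s$ is an eigenvector of $\Pi$. It is then an eigenvector of $M$ with eigenvalue in $\frac12\Z$, and this eigenvalue must be $0$. So $p_s=2$ if $\sigma_s$ is supported on $\Gamma_1$, and $p_s=0$ otherwise. Thus $M$ is the compression to $V_1$ of a projector of rank
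$$j=\frac{a+1}2=(g-1)\kappa+\frac12,\qquad1\le j\le\frac g2\le\dim V_1,$$
and ${\rm tr}\,M=j-q\kappa-z$. On a $j$-dimensional subspace of $V_1$ containing the image of $M$, the trace of $\widetilde I$ is $j-(j+q)\kappa-z$. By the Cauchy--Schwarz inequality,
$$|\widetilde I|^2+2z^2\ge\frac{(j-(j+q)\kappa)^2}{j+\frac12}.$$
Since $q\le g/2$, we have $j-(j+q)\kappa\ge j-(j+\frac g2)\kappa=(j+\frac12)y$. So the right side is at least $y^2$, a contradiction.

\smallskip
{\em Case 4: the orbit of the bridge has $d\ge2$ elements.} The group $\G$ acts without inversions on the tree obtained by contracting all edges other than bridges, so it fixes a vertex of this tree. Take for $\Gamma_1$ the side away from that vertex. Its $d$ translates are disjoint. Hence $\kappa\le\frac12$, and $\|\Pi\sigma\|^2\le\frac12$ for every unit vector $\sigma$ which has a weight. This applies to the $\sigma_s$ and to the unit vectors of $V_0$.

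From $\langle M\sigma_s,\sigma_s\rangle<\frac12$ we get $p_s\ge0$. Let $\pi_0$ be the projector onto $V_0$. The operator norm of $\Pi_{11}$ equals that of $\Pi-\Pi\pi_0\Pi$, which is at least $\frac12$. So $M\ne\Pi_{11}$, and $\sum p_s>0$.

Let $\gamma$ be the sum of the $g_v$ over the vertices in the image of $\Gamma_1$. We claim that $a\ge2\gamma-1$, and may assume $\gamma>0$. These vertices have $m_v\ge n_v\ge d$. The reduced image $D\subset X$ of the corresponding curves is connected, with $p_a(D)\ge\gamma$. If $D^2<0$, then
$$da=\sum m_vK_X\cdot C_v\ge d\,K_X\cdot D\ge d(2\gamma-1).$$
If $D^2=0$, then $D$ is the support of $F$. In this case $da=2g-2\ge2di-2$, so $a\ge2i-1\ge2\gamma-1$. The claim is proved.

The space $W={\rm Im}\,\Pi\cap V_1$ has dimension at least $i-\gamma$, since $\dim\Pi(V_0)\le\gamma$. By the claim, $0<\sum p_s\le2\dim W$. The trace of the compression of $M$ to $W$ is therefore at least
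$$\dim W-\frac14\sum p_s\ge\frac12\dim W>0.$$
So $M$ has an eigenvalue at least $\frac12$, again a contradiction.
\end{proof}

\section{The slope inequality and its sharpness}

\begin{teo}\label{main}
Let $f$ be a relatively minimal fibration of genus $g\ge2$ which is not locally trivial. Then
$$\lambda_f\ge\frac{4(g-1)}{g-\min\{q_f,\lfloor g/2\rfloor\}}.$$
If $u_f\le g/2$, then also $\lambda_f\ge4(g-1)/(g-u_f)$.
\end{teo}
\begin{proof}
Suppose that $f$ has a flat system of rank $q\le g/2$. Then $(g-q)K_f^2\ge4(g-1)\chi_f$. For $q=0$ this is Xiao's inequality \cite{xiao}. For $q\ge1$ it follows from Proposition \ref{localization} and Theorem \ref{local}.

The restrictions to the fibres of the holomorphic $1$-forms on $X$ form a constant flat system of rank $q_f$. It has subsystems of every smaller rank, which gives the first assertion.

Over $B^\circ$, the unitary summand of $f_*\omega_{X/B}$ is generated by sections which are flat for the Gauss--Manin connection and invariant under the local monodromies (\cite{cd}; see \cite[\S2.1]{gst}). It is thus a flat system of rank $u_f$, which gives the second assertion.
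\end{proof}

The following construction is the one used in \cite[\S4]{bs} to test the conjecture.

\begin{ex}\label{sharp}
{\rm Let $1\le q\le g/2$ and $m=g-2q+1$. Let $D$ be a curve of genus $q$ which is a double cover of $\mathbb P^1$, and let $w$ be a ramification point. On $\mathbb P^1\times D$ put $L=\mathcal O(n)\boxtimes\mathcal O(mw)$, with $n\ge1$. Let $X$ be the double cover branched on a smooth member of $|2L|$.

The projection $f:X\to\mathbb P^1$ is relatively minimal of genus $g$. It has $q_f=q$, because $H^1(L^{-1})=0$. The double cover formulae give
$$K_f^2=4n(g-1),\qquad\chi_f=n(g-q).$$
So equality holds in Theorem \ref{main}.}
\end{ex}

\begin{thebibliography}{GST}
\bibitem[BN]{bn} M. Baker, J. Nicaise, {\em Weight functions on Berkovich curves}, Algebra Number Theory 10 (2016).
\bibitem[BR]{br} M. Baker, R. Rumely, {\em Harmonic analysis on metrized graphs}, Canad. J. Math. 59 (2007).
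\bibitem[BS]{bs} M. A. Barja, L. Stoppino, {\em Linear stability of projected canonical curves with applications to the slope of fibred surfaces}, J. Math. Soc. Japan 60 (2008); arXiv:math/0612030.
\bibitem[CD]{cd} F. Catanese, M. Dettweiler, {\em Answer to a question by Fujita on variation of Hodge structures}, Adv. Stud. Pure Math. 74 (2017).
\bibitem[CR]{cr} T. Chinburg, R. Rumely, {\em The capacity pairing}, J. Reine Angew. Math. 434 (1993).
\bibitem[Ci]{cinkir} Z. Cinkir, {\em Zhang's conjecture and the effective Bogomolov conjecture over function fields}, Invent. Math. 183 (2011).
\bibitem[CH]{ch} M. Cornalba, J. Harris, {\em Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
\bibitem[GST]{gst} V. Gonz\'alez-Alonso, L. Stoppino, S. Torelli, {\em On the rank of the flat unitary summand of the Hodge bundle}, arXiv:1709.05670.
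\bibitem[HR]{hr} R. Hain, D. Reed, {\em On the Arakelov geometry of moduli spaces of curves}, J. Differential Geom. 67 (2004).
\bibitem[dJ]{dj} R. de Jong, {\em Normal functions and the height of Gross--Schoen cycles}, arXiv:1207.6502.
\bibitem[dJS]{djs} R. de Jong, F. Shokrieh, {\em Jumps in the height of the Ceresa cycle}, arXiv:2104.10060.
\bibitem[Ka]{kaw} N. Kawazumi, {\em Johnson's homomorphisms and the Arakelov--Green function}, arXiv:0801.4218.
\bibitem[LZ1]{lz1} X. Lu, K. Zuo, {\em On the slope of hyperelliptic fibrations with positive relative irregularity}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem[LZ2]{lz2} X. Lu, K. Zuo, {\em On the slope conjecture of Barja and Stoppino for fibred surfaces}, arXiv:1504.06276.
\bibitem[RS]{rs} E. Riva, L. Stoppino, {\em The slope of fibred surfaces: unitary rank and Clifford index}, Proc. London Math. Soc. 124 (2022).
\bibitem[Ta]{tan} S.-L. Tan, {\em On the invariants of base changes of pencils of curves, I}, Manuscripta Math. 84 (1994); {\em II}, Math. Z. 222 (1996).
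\bibitem[Wi]{wilms} R. Wilms, {\em Degeneration of Riemann theta functions and of the Zhang--Kawazumi invariant with applications to a uniform Bogomolov conjecture}, arXiv:2101.04024.
\bibitem[Xi]{xiao} G. Xiao, {\em Fibered algebraic surfaces with low slope}, Math. Ann. 276 (1987).
\bibitem[Zh]{zhang} S.-W. Zhang, {\em Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010).
\end{thebibliography}
\end{document}
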